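\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\bb}{\mathfrak b}
\newcommand{\dd}{\mathfrak d}
\newcommand{\g}{\mathfrak g}
\newcommand{\uu}{\mathfrak u}
\newcommand{\rr}{\mathfrak r}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathcal R}
\DeclareMathOperator{\nxt}{next}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}

\begin{document}

\title{Groupwise Density and the Size of the Continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in ZFC that $\uu<\g$ implies $2^{\aleph_0}=\aleph_2$. The weaker principle of filter dichotomy already implies $\uu=\aleph_1$ and $2^{\aleph_0}=\aleph_2$. The main step is to show that near coherence of filters is incompatible with the existence of a $P_{\aleph_2}$-point.
\end{abstract}

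\maketitle

\section{Introduction}

All filters in this paper are proper filters on $\omega$ that contain the cofinite sets. We identify subsets of $\omega$ with elements of $2^\omega$, and we add them pointwise modulo 2. The image of a filter $\F$ under a function $f$ is $f(\F)=\{A\mid f^{-1}(A)\in\F\}$. A filter is \emph{feeble} if some finite-to-one image of it is the cofinite filter. By a theorem of Talagrand \cite{Tal}, the feeble filters are exactly the meager ones.

A family of infinite subsets of $\omega$ is \emph{groupwise dense} if it is closed downward under almost-inclusion and contains, for each partition of $\omega$ into finite intervals, a union of infinitely many of those intervals. Equivalently, it is downward-closed and non-meager \cite{Bmon}. The least number of such families with empty intersection is $\g$. If the families must also be closed under finite unions, the resulting cardinal is $\g'$, often written $\g_f$. As usual, $\bb$ and $\dd$ are the bounding and dominating numbers, and $\uu$ is the least size of a base for an ultrafilter. Standard facts about these cardinals, such as $\bb\leq\uu$, can be found in \cite{Bhand}.

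The principle of \emph{filter dichotomy} (FD) says that every filter either is feeble or has a finite-to-one image that is an ultrafilter. Two ultrafilters $\U$ and $\V$ are \emph{nearly coherent} if $f(\U)=f(\V)$ for some finite-to-one $f$, and \emph{near coherence of filters} (NCF) says that every two ultrafilters are nearly coherent. Blass and Laflamme \cite{BL} showed that $\uu<\g$ is consistent and that
\[
\uu<\g\ \Longrightarrow\ \text{FD}\ \Longrightarrow\ \text{NCF}.
\]
By work of Laflamme \cite{Laf} and Blass \cite{Bgd}, $\uu<\g$ is equivalent to a classification of all monotone subsets of $[\omega]^\omega$, the \emph{semifilter trichotomy}: every upward-closed family is meager, is comeager, or has a finite-to-one image that is an ultrafilter.

The published models of $\uu<\g$ come from countable-support iterations and so satisfy $2^{\aleph_0}=\aleph_2$. Whether the continuum can be larger has, to our knowledge, remained open. It is known that $\uu<\g$ implies $\bb=\uu$ and $\g=\dd=2^{\aleph_0}$ \cite{Bgd}. With Shelah's inequality $\g\leq\bb^+$ \cite{She}, this gives $2^{\aleph_0}=\uu^+$, but it puts no bound on $\uu$. We shall prove that there is only one possibility:
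\begin{quote}
\emph{If $\uu<\g$, or even if FD holds, then $\uu=\aleph_1$ and $2^{\aleph_0}=\aleph_2$.}
\end{quote}

In Section~2, we attach a filter on $\omega$ to each subadditive function on pairs of countable ordinals, and we collect some standard tools.

In Section~3, we prove that such a filter is never included in a $P_{\aleph_2}$-point generated by fewer than $\dd$ sets. It follows that NCF rules out $P_{\aleph_2}$-points.

In Section~4, we deduce the result displayed above.

Section~5 discusses how far the hypotheses can be weakened. In particular, we show that NCF implies $\bb=\aleph_1$ provided $\uu<\aleph_{\omega_1}$.

\section{Subadditive Functions}

We call a function $\rho$ that assigns a natural number $\rho(\gamma,\delta)$ to each pair $\gamma<\delta<\omega_1$ \emph{subadditive} if all the sets
\[
F_\delta(i)=\{\gamma<\delta\mid\rho(\gamma,\delta)\leq i\}
\]
are finite and, whenever $\beta<\gamma<\delta$,
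\[
\rho(\beta,\delta)\leq\max\{\rho(\beta,\gamma),\rho(\gamma,\delta)\}
\quad\text{and}\quad
\rho(\beta,\gamma)\leq\max\{\rho(\beta,\delta),\rho(\gamma,\delta)\}.
\]
Todorcevic \cite{Tpart,Twalks} showed in ZFC that such functions exist.

For the reader's convenience, here is a construction. The two inequalities together say that $F_\gamma(i)=F_\delta(i)\cap\gamma$ whenever $\gamma\in F_\delta(i)$. So it suffices to define finite sets $F_\delta(0)\subseteq F_\delta(1)\subseteq\dots$ that have union $\delta$ and satisfy this coherence condition. Put $F_0(i)=\emptyset$ and $F_{\delta+1}(i)=F_\delta(i)\cup\{\delta\}$. If $\delta$ is the limit of $\delta_0<\delta_1<\dots$, choose $0=n_0<n_1<\dots$ with $\delta_m\in F_{\delta_{m+1}}(n_{m+1})$, and put $F_\delta(i)=F_{\delta_m}(i)$ for $n_m\leq i<n_{m+1}$. Coherence is inherited from the earlier stages. With the choice of the $n_m$, it implies that the sets $F_\delta(i)$ increase with $i$ and exhaust $\delta$.

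For subadditive $\rho$, let $\R(\rho)$ consist of those $Y\subseteq\omega$ for which $\omega_1$ can be colored with countably many colors so that $\rho(\gamma,\delta)\in Y$ whenever $\gamma<\delta$ have the same color. This definition is modeled on Raisonnier's filter \cite{Rai} and on the filters that Todorcevic associates to coherent trees \cite{Twalks}.

The family $\R(\rho)$ is a filter. It is closed under intersections because two colorings have a common refinement, and it is proper because some color is used twice. It contains $\{n\mid n>i\}$ because we can inductively give each $\delta$ a color not used on the finite set $F_\delta(i)$.

By an \emph{interval map} we mean a non-decreasing surjection $\varphi:\omega\to\omega$. Its fibers form a partition of $\omega$ into finite intervals. If $\rho$ is subadditive, then so is $\varphi\circ\rho$, and the definitions give
\[
\varphi(\R(\rho))=\R(\varphi\circ\rho).
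\]

The next two lemmas are standard in the theory of near coherence (cf.\ \cite{Bncf,Bhand}). We include their short proofs. For infinite $X\subseteq\omega$, we write $\nxt(X,n)$ for the least element of $X$ that is $\geq n$.

\begin{lemma}\label{interval}
If some finite-to-one image of $\F$ is an ultrafilter, then $\varphi(\F)$ is an ultrafilter for some interval map $\varphi$. Nearly coherent ultrafilters have the same image under some interval map.
\end{lemma}

\begin{proof}
Let $f$ be finite-to-one with $f(\F)$ an ultrafilter. Partition $\omega$ into consecutive finite intervals $K_0,K_1,\dots$ so that every fiber of $f$ lies in the union of two adjacent intervals. Let $h(n)$ be the index of the first interval that meets the fiber containing $n$. As $h$ factors through $f$, the filter $h(\F)$ is an ultrafilter. So $h$ has constant parity on a set in $\F$.

If that parity is even, let $\varphi$ have fibers $K_0\cup K_1$, $K_2\cup K_3,\dots$. If it is odd, use $K_0$, $K_1\cup K_2,\dots$. In both cases $\varphi=\lceil h/2\rceil$ on a set in $\F$, so $\varphi(\F)$ is an ultrafilter. For the second assertion, apply the first to the intersection of the two ultrafilters.
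\end{proof}

\begin{lemma}\label{small}
Let $H$ be a family of fewer than $\dd$ functions $\omega\to\omega$.
\begin{enumerate}
\item[(a)] There are $0=k_0<k_1<\dots$ such that each $f\in H$ satisfies $f(k_i)\leq k_{i+1}$ for infinitely many $i$.
\item[(b)] If the ultrafilter $\W$ has a base of size $<\dd$, then there is $g:\omega\to\omega$ such that $\{i\mid f(i)<g(i)\}\in\W$ for all $f\in H$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), we may assume that each $f\in H$ is increasing and satisfies $f(k)>k$. Choose the sequence $(k_i)$ so that it is not eventually majorized by any of the functions $i\mapsto f^{2i}(0)$, where the exponent denotes iteration. If $k_{i+1}<f(k_i)$ for all $i\geq m$, then
\[
k_i\leq f^{i-m}(k_m)\leq f^{i-m+k_m}(0)\leq f^{2i}(0)
\]
for all large $i$, a contradiction.

For (b), choose a non-decreasing $g$ that is not eventually majorized by any of the functions $n\mapsto f(\nxt(X,n))$, for $f\in H$ and $X$ in the base. If $g(n)>f(\nxt(X,n))$, then $i=\nxt(X,n)$ satisfies $f(i)<g(i)$. Thus $\{i\mid f(i)<g(i)\}$ meets every member of $\W$ and so belongs to $\W$.
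\end{proof}

\section{P-Points with Small Bases}

An ultrafilter $\U$ is a \emph{$P_\kappa$-point} if, for any fewer than $\kappa$ members of $\U$, there is a member of $\U$ almost included in all of them. Finite-to-one images preserve this property, and they preserve the property of having a base of size $<\dd$.

Blass and Shelah \cite{BS} constructed models containing $P_{\aleph_2}$-points with bases of size $<\dd$. Canjar showed that NCF fails in those models, and Mildenberger showed that they have infinitely many near-coherence classes; see \cite{Minf}. In this section we show that NCF fails in every model with a $P_{\aleph_2}$-point.

\begin{theorem}\label{main}
Let $\U$ be a $P_{\aleph_2}$-point with a base of size $<\dd$, and let $\rho$ be subadditive. Then $\R(\rho)\not\subseteq\U$.
\end{theorem}

The plan is to construct sets $a_\delta\subseteq\omega$, for $\delta<\omega_1$, so that $a_\gamma+a_\delta$ tends to change value at a place determined by $\gamma$ and $\rho(\gamma,\delta)$. On a single set in $\U$, every $a_\delta$ is eventually constant. If $a_\gamma$ and $a_\delta$ are constant there from the same point on, then the change of value must be cancelled. Counting the possible cancellations will show that, for fixed $\delta$, such $\gamma$ give only a sparse set of values $\rho(\gamma,\delta)$.

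\begin{proof}
For $\delta<\omega_1$ and $k\in\omega$, let $N_\delta(k)$ be the number of $\beta<\delta$ with $\rho(\beta,\delta)<k$. For each $\delta$ and each $B$ in the given base of $\U$, consider the function sending $k$ to the least $l$ such that $|B\cap[k,l)|>2N_\delta(k)$. The base is uncountable, so $\aleph_1<\dd$ and there are fewer than $\dd$ of these functions. Lemma~\ref{small}(a) therefore gives a partition of $\omega$ into intervals $K_i=[k_i,k_{i+1})$ such that, for all $B\in\U$ and all $\delta<\omega_1$,
\begin{equation*}
|B\cap K_i|>2N_\delta(k_i)\quad\text{for infinitely many }i.\tag{$*$}
\end{equation*}

Let $\varphi$ be the interval map with fibers $K_i$, and put $\W=\varphi(\U)$ and $\sigma=\varphi\circ\rho$. Then $\W$ is a $P_{\aleph_2}$-point with a base of size $<\dd$, and $\sigma$ is subadditive. Exactly $N_\delta(k_i)$ ordinals $\beta<\delta$ satisfy $\sigma(\beta,\delta)<i$.

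By induction on $\gamma<\omega_1$, we choose functions $p_\gamma,q_\gamma,r_\gamma:\omega\to\omega$ with the following properties.
\begin{enumerate}
\item $i<p_\gamma(i)<q_\gamma(i)<r_\gamma(i)$ for all $i$.
\item If $\beta<\gamma$, $\sigma(\beta,\gamma)\leq i$, and $j\leq i$, then $r_\beta(j)\leq p_\gamma(i)$.
\item For each $B\in\U$, the set of $i$ such that $B$ meets both $[p_\gamma(i),q_\gamma(i))$ and $[q_\gamma(i),r_\gamma(i))$ belongs to $\W$.
\end{enumerate}
For each $i$, there are only finitely many lower bounds for $p_\gamma(i)$ to respect, so $p_\gamma$ can be chosen. Next apply Lemma~\ref{small}(b) to the functions $i\mapsto\nxt(B,p_\gamma(i))$, for $B$ in the base of $\U$. Let $q_\gamma$ be the resulting function, increased if necessary to exceed $p_\gamma$ everywhere. Obtain $r_\gamma$ from $q_\gamma$ in the same way. Then (3) holds.

For $\gamma<\delta$ and $i=\sigma(\gamma,\delta)$, define the intervals
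\[
I(\gamma,\delta)=[p_\gamma(i),r_\gamma(i))
\quad\text{and}\quad
J(\gamma,\delta)=[q_\gamma(i),r_\gamma(i)).
\]
They depend on $\delta$ only through $i$. Define $a_\delta\in2^\omega$ by
\[
a_\delta=\sum_{\beta<\delta}J(\beta,\delta).
\]
By (1), $n\in J(\beta,\delta)$ implies $\sigma(\beta,\delta)<n$. So each $n$ belongs to only finitely many of the summands, and the sum modulo 2 is well defined.

\begin{lemma}\label{identity}
Let $\gamma<\delta$ and $i=\sigma(\gamma,\delta)$.
\begin{enumerate}
\item[(a)] If $\gamma<\beta<\delta$ and $\sigma(\beta,\delta)\geq i$, then $I(\gamma,\delta)$ lies entirely below $I(\beta,\delta)$.
\item[(b)] On the interval $I(\gamma,\delta)$ we have
\[
a_\gamma+a_\delta=J(\gamma,\delta)+
\sum_{\substack{\gamma<\beta<\delta\\ \sigma(\beta,\delta)<i}}J(\beta,\delta).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), let $i'=\sigma(\beta,\delta)$. Subadditivity gives $\sigma(\gamma,\beta)\leq\max\{i,i'\}=i'$. Since also $i\leq i'$, requirement (2) at stage $\beta$ gives $r_\gamma(i)\leq p_\beta(i')$.

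For (b), consider the terms of $a_\gamma+a_\delta$ that have been omitted on the right side. Those with $\gamma<\beta<\delta$ vanish on $I(\gamma,\delta)$ by (a). Each $\beta<\gamma$ contributes $J(\beta,\gamma)+J(\beta,\delta)$. If $\sigma(\beta,\gamma)=\sigma(\beta,\delta)$, these two intervals are equal and cancel. Otherwise, subadditivity implies that the larger of $\sigma(\beta,\gamma)$ and $\sigma(\beta,\delta)$ is at most $i$. Then (2) shows that both intervals lie below $p_\gamma(i)$, so both vanish on $I(\gamma,\delta)$.
\end{proof}

Each $a_\gamma$ is constant on a set in $\U$. Because $\U$ is a $P_{\aleph_2}$-point, we can fix $B\in\U$ on which all the $a_\gamma$ are eventually constant. Let $X_\gamma\in\W$ be the set described in (3) for this $B$. Because $\W$ is a $P_{\aleph_2}$-point, we can fix $X\in\W$ almost included in all the $X_\gamma$. For each $\gamma$, choose $t(\gamma)\in\omega$ so that
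\[
a_\gamma\text{ is constant on }B-t(\gamma)
\quad\text{and}\quad
X-t(\gamma)\subseteq X_\gamma.
\]
Here, as usual, a natural number is the set of its predecessors. Put
\[
D_\delta=\{\rho(\gamma,\delta)\mid\gamma<\delta\text{ and }t(\gamma)=t(\delta)\}.
\]

\begin{lemma}\label{thin}
No $D_\delta$ belongs to $\U$.
\end{lemma}

\begin{proof}
Fix $\delta$, and fix $i\in X$ with $i\geq t(\delta)$. Let $\Gamma$ be the set of $\gamma<\delta$ with $t(\gamma)=t(\delta)$ and $\sigma(\gamma,\delta)=i$. By Lemma~\ref{identity}(a), the intervals $I(\gamma,\delta)$ for $\gamma\in\Gamma$ are pairwise disjoint. Let $E$ consist of the first and last elements of the intervals $J(\beta,\delta)$ with $\beta<\delta$ and $\sigma(\beta,\delta)<i$. Thus $|E|\leq2N_\delta(k_i)$.

We claim that $I(\gamma,\delta)$ meets $E$ for each $\gamma\in\Gamma$. Since $i\in X_\gamma$, there are $m,n\in B$ with
\[
p_\gamma(i)\leq m<q_\gamma(i)\leq n<r_\gamma(i).
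\]
Both $m$ and $n$ exceed $i\geq t(\gamma)=t(\delta)$, so $a_\gamma+a_\delta$ takes the same value at $m$ and $n$. But $J(\gamma,\delta)$ contains $n$ and not $m$. By Lemma~\ref{identity}(b), some $J(\beta,\delta)$ with $\sigma(\beta,\delta)<i$ must also contain exactly one of $m$ and $n$. Its first or last element then lies in $[m,n]\subseteq I(\gamma,\delta)$, which proves the claim.

It follows that $|\Gamma|\leq|E|$. Every element of $D_\delta\cap K_i$ has the form $\rho(\gamma,\delta)$ with $\gamma\in\Gamma$. We have therefore shown that
\[
|D_\delta\cap K_i|\leq2N_\delta(k_i)\quad\text{for all }i\in X-t(\delta).
\]
The set $D_\delta\cap\varphi^{-1}(X)$ is disjoint from $K_i$ when $i\notin X$, so it has at most $2N_\delta(k_i)$ elements in $K_i$ for every $i\geq t(\delta)$. By $(*)$, it is not in $\U$. As $\varphi^{-1}(X)\in\U$, we conclude that $D_\delta\notin\U$.
\end{proof}

Using once more that $\U$ is a $P_{\aleph_2}$-point, choose $A\in\U$ almost disjoint from every $D_\delta$, and choose $s(\delta)\in\omega$ with $A\cap D_\delta\subseteq s(\delta)$. By induction on $\delta$, choose $e(\delta)\in\omega$ different from $e(\gamma)$ for the finitely many $\gamma<\delta$ with $\rho(\gamma,\delta)<s(\delta)$. Give $\delta$ the color $(t(\delta),e(\delta))$.

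If $\gamma<\delta$ have the same color, then $\rho(\gamma,\delta)\in D_\delta$ and $\rho(\gamma,\delta)\geq s(\delta)$, so $\rho(\gamma,\delta)\notin A$. Thus $\omega-A$ belongs to $\R(\rho)$ but not to $\U$.
\end{proof}

\begin{theorem}\label{ncf}
If NCF holds, then there is no $P_{\aleph_2}$-point.
\end{theorem}

\begin{proof}
Assume NCF, and suppose $\U$ is a $P_{\aleph_2}$-point. Blass \cite{Bncf} proved that NCF implies $\uu<\dd$. So $\U$ is nearly coherent with an ultrafilter that has a base of size $<\dd$. Replacing $\U$ by their common image, we may assume that $\U$ itself has such a base.

Let $\rho$ be subadditive, and extend $\R(\rho)$ to an ultrafilter $\V$. By NCF and Lemma~\ref{interval}, there is an interval map $\varphi$ with $\varphi(\V)=\varphi(\U)$. Then
\[
\R(\varphi\circ\rho)=\varphi(\R(\rho))\subseteq\varphi(\U).
\]
This contradicts Theorem~\ref{main}, applied to $\varphi(\U)$ and $\varphi\circ\rho$.
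\end{proof}

\section{The Filter Dichotomy}

We now combine Theorem~\ref{ncf} with Shelah's theorem \cite{She} that, in ZFC,
\[
\g\leq\g'\leq\bb^+.
\]
The other ingredients, Lemmas \ref{tower} and \ref{ideals} below, are versions of known consequences of $\uu<\g$ and of FD (cf.\ \cite{Bgd,Mgd}). We prove them in order to make clear that FD suffices.

\begin{theorem}\label{fd}
If FD holds, then $\bb=\uu=\aleph_1$ and $\dd=\g'=2^{\aleph_0}=\aleph_2$.
\end{theorem}

\begin{proof}
Assume FD. Then NCF holds, and so $\bb\leq\uu<\dd$.

\begin{lemma}\label{tower}
There is a $P_\bb$-point with a base of size $\bb$.
\end{lemma}

\begin{proof}
Fix an unbounded sequence of non-decreasing functions $f_\alpha$, for $\alpha<\bb$, each of which eventually majorizes its predecessors. Since $\bb<\dd$, there is a function $h$ that no $f_\alpha$ eventually majorizes. The sets
\[
A_\alpha=\{n\mid f_\alpha(n)<h(n)\}
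\]
are infinite and almost decreasing. Together with the cofinite sets, they generate a filter $\F$.

Suppose $\F$ is feeble, as witnessed by $f$. Then each $A_\alpha$ meets all but finitely many fibers of $f$. For each $k$, choose a non-empty fiber $S_k$ all of whose elements exceed $k$. Given $\alpha$, for all large $k$ there is $n\in A_\alpha\cap S_k$, and then
\[
f_\alpha(k)\leq f_\alpha(n)<h(n)\leq\max h[S_k].
\]
This contradicts the unboundedness of the $f_\alpha$.

By FD, therefore, $f(\F)$ is an ultrafilter for some finite-to-one $f$. It is generated by the cofinite sets and the almost decreasing sequence of sets $f[A_\alpha]$. As $\bb$ is regular, it is a $P_\bb$-point.
\end{proof}

\begin{lemma}\label{ideals}
$2^{\aleph_0}\leq\g'$.
\end{lemma}

\begin{proof}
An ultrafilter contains at most one member of an almost disjoint family, and there are such families of size $2^{\aleph_0}$. So an intersection of fewer than $2^{\aleph_0}$ ultrafilters is never the cofinite filter. Its finite-to-one images are intersections of the same sort, so it is not feeble. By FD and Lemma~\ref{interval}, any fewer than $2^{\aleph_0}$ ultrafilters therefore have the same image under a single interval map.

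Let fewer than $2^{\aleph_0}$ groupwise dense families $G_\xi$ be given, each closed under finite unions. We must find a common member. We may discard any $G_\xi$ that contains all the infinite sets. The complements of the members of $G_\xi$, together with the cofinite sets, then form a filter $\F_\xi$. It is not feeble: for any finite-to-one function, groupwise density gives a member of $G_\xi$ that includes infinitely many non-empty fibers. So there is an interval map $\varphi_\xi$ such that $\U_\xi=\varphi_\xi(\F_\xi)$ is an ultrafilter.

Write the $i$th fiber of $\varphi_\xi$ as $[l_\xi(i),r_\xi(i)]$. Choose an interval map $\varphi$ that sends all the ultrafilters $l_\xi(\U_\xi)$ and $r_\xi(\U_\xi)$ to one ultrafilter $\W$. We claim that
\[
S_\xi=\{i\mid\varphi(l_\xi(i))<\varphi(r_\xi(i))\}\notin\U_\xi.
\]
Otherwise, by taking every second element of $S_\xi$, we obtain a subset $Y\in\U_\xi$ such that an element of $S_\xi$ lies strictly between any two elements of $Y$. The non-degenerate intervals $[\varphi(l_\xi(i)),\varphi(r_\xi(i))]$ for $i\in Y$ are then pairwise disjoint. Their left endpoints and their right endpoints form disjoint members of $\W$, which is impossible.

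Now choose an infinite $A\notin\W$. For a set of $i$ in $\U_\xi$, the map $\varphi$ is constant on the $i$th fiber of $\varphi_\xi$, with value outside $A$. So the complement of $\varphi^{-1}(A)$ belongs to $\F_\xi$. Hence the infinite set $\varphi^{-1}(A)$ belongs to every $G_\xi$.
\end{proof}

If $\bb>\aleph_1$, then the ultrafilter of Lemma~\ref{tower} is a $P_{\aleph_2}$-point, contrary to Theorem~\ref{ncf}. So $\bb=\aleph_1$, and the same lemma gives $\uu=\aleph_1$. By Lemma~\ref{ideals} and Shelah's theorem,
\[
\aleph_1=\uu<\dd\leq2^{\aleph_0}\leq\g'\leq\bb^+=\aleph_2.\qedhere
\]
\end{proof}

\begin{corollary}
If $\uu<\g$, or equivalently if the semifilter trichotomy holds, then $\uu=\aleph_1$ and $\g=2^{\aleph_0}=\aleph_2$.
\end{corollary}

\begin{proof}
The inequality $\uu<\g$ implies FD \cite{BL}, and $\g\leq2^{\aleph_0}$.
\end{proof}

\begin{corollary}
If $2^{\aleph_0}\neq\aleph_2$, then there is a non-meager filter no finite-to-one image of which is an ultrafilter.
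\end{corollary}

\begin{proof}
FD fails by Theorem~\ref{fd}, and non-feeble filters are non-meager \cite{Tal}.
\end{proof}

The result can also be stated as an inequality provable in ZFC. The \emph{unsplitting number} $\rr$ is the least size of a family of infinite subsets of $\omega$ such that no single set splits every member into two infinite pieces. Clearly $\rr\leq\uu$.

\begin{corollary}
$\g\leq\max(\rr,\aleph_2)$. If $2^{\aleph_0}\neq\aleph_2$, then $\g\leq\rr$.
\end{corollary}

\begin{proof}
Aubrey \cite{Aub} proved that $\rr\geq\min(\uu,\dd)$. Since $\g\leq\dd$, the inequality $\rr<\g$ implies $\uu=\rr<\g$. By the first corollary, it then implies $\g=2^{\aleph_0}=\aleph_2$.
\end{proof}

\section{Variants}

There are two natural ways to try to weaken the hypotheses in Section~4. One is to replace $\uu<\g$ by $\bb<\g$. In the setting of \cite{Bmon}, this says that the filter of non-meager monotone sets has greater additivity than the ideal of meager ones. That is not enough, for Mildenberger and Shelah \cite{MSccc} proved the consistency of $\aleph_2\leq\bb<\g$.

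The other is to replace FD by NCF, which is strictly weaker \cite{MSncf}. Here the conclusion $\bb=\aleph_1$ survives, at least if $\uu$ is not very large.

\begin{theorem}\label{variant}
If NCF holds and $\uu<\aleph_{\omega_1}$, then $\bb=\aleph_1$.
\end{theorem}

\begin{proof}
We need a familiar covering fact. If $S$ has infinite cardinality $\lambda<\aleph_{\omega_1}$, then there is a family $C(S)$ of at most $\lambda$ subsets of $S$, each of size $\leq\aleph_1$, such that every subset of $S$ of size $\leq\aleph_1$ is covered by countably many members of $C(S)$. This is trivial for $\lambda\leq\aleph_1$. Any larger $\lambda<\aleph_{\omega_1}$ has cofinality different from $\omega_1$, so each subset of $\lambda$ of size $\leq\aleph_1$ is a countable union of bounded sets. The union of the families obtained inductively for the infinite ordinals below $\lambda$ is then as required.

Suppose $\bb>\aleph_1$, and let $\U$ be an ultrafilter with a base of size $\uu$. We have $\aleph_2\leq\uu<\dd$. Build an increasing sequence of sets $H_\xi\subseteq\omega^\omega$, for $\xi<\omega_2$, each of size $\uu$. Let $H_0$ consist of the functions $k\mapsto\nxt(B,k)+1$ for $B$ in the base. Put into $H_{\xi+1}$ the pointwise maximum of any two members of $H_\xi$, and an eventual upper bound for each member of $C(H_\xi)$. These bounds exist because $\bb>\aleph_1$. Take unions at limit stages, and let $H$ be the union of all the $H_\xi$.

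Apply Lemma~\ref{small}(a) to $H$, and let $\varphi$ be the interval map with fibers $[k_i,k_{i+1})$. The sets
\[
L_f=\{i\mid f(k_i)\leq k_{i+1}\}\qquad(f\in H)
\]
are infinite, and the family of these sets is closed under finite intersections. By the choice of $H_0$, each member of $\varphi(\U)$ includes one of them. Since $\varphi(\U)$ is an ultrafilter, they form a base for it.

Any $\aleph_1$ functions from $H$ lie in a single $H_\xi$. So there are countably many $g_n\in H_{\xi+1}$ such that each of the given functions is eventually majorized by some $g_n$. Thus, for any $\aleph_1$ members of $\varphi(\U)$, there are countably many sets $L_{g_n}\in\varphi(\U)$ such that each of the given members almost includes some $L_{g_n}$. By Ketonen's theorem \cite{Ket}, an ultrafilter with a base of size $<\dd$ is a $P_{\aleph_1}$-point, so one member of $\varphi(\U)$ is almost included in all the $L_{g_n}$. Hence $\varphi(\U)$ is a $P_{\aleph_2}$-point, contrary to Theorem~\ref{ncf}.
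\end{proof}

We do not know whether the bound on $\uu$ can be removed from Theorem~\ref{variant}, or whether NCF implies $\uu=\aleph_1$.

\end{document}
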